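\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip}
\usepackage[hidelinks]{hyperref}

\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{alphacorollary}[alphatheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\codim}{codim}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\M}{\mathrm{M}}
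\newcommand{\T}{\mathrm{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\st}{\textup{-st}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\sm}{\mathrm{sm}}

\title{Cohomology vanishing and rigidity\\ for singular quiver moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $c$ be the codimension of the strictly semistable locus in a moduli space of
quiver representations. We show that on the stable locus the endomorphism bundle of
the universal representation has no cohomology in degrees $1,\dots,c-2$. This holds
for every quiver, dimension vector and stability parameter, in every characteristic,
and the range is optimal. The proof extends the bundle to a maximal Cohen--Macaulay
sheaf. As applications we obtain Schofield's partial tilting conjecture and the
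Cohen--Macaulay property of trace rings in arbitrary characteristic, and a rigidity
theorem for singular quiver moduli.
\end{abstract}

\tableofcontents

\section{Introduction}
To a quiver $Q$, a dimension vector $\dd$ and a stability parameter $\theta$,
King \cite{King} attaches a normal variety $\M^\theta=\M^\theta(Q,\dd)$, the moduli
space of $\theta$-semistable representations. The stable representations form a smooth
open subset $\M^{\theta\st}$. When $\dd$ is indivisible, this subset carries a
universal representation $\cU=\bigoplus_{i\in Q_0}\cU_i$. The bundles
\[
  \cE_{i,j}=\cU_i^\vee\otimes\cU_j
\]
exist on $\M^{\theta\st}$ for every $\dd$, even if $\cU$ does not; see
Section~\ref{section:moduli}.

Belmans, Brecan, Franzen, Petrella and Reineke \cite[Theorem~A]{BBFPR} proved that
$\cE_{i,j}$ has no higher cohomology under three assumptions: the characteristic is
zero, $\dd$ is $\theta$-coprime, and $\dd$ is strongly amply $\theta$-stable. Belmans
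and Petrella \cite{BP} weakened the third one to \emph{ample stability}, which asks
that the non-stable representations have codimension at least two in the
representation variety.

We remove all three assumptions. Without coprimality $\M^{\theta\st}$ can have a
boundary in $\M^\theta$, and then one cannot expect vanishing in all positive degrees.
The correct range is governed by
\begin{equation}\label{equation:c}
  c=\codim_{\M^\theta}\bigl(\M^\theta\setminus\M^{\theta\st}\bigr),
\end{equation}
where $c=\infty$ if the boundary is empty.

\begin{alphatheorem}\label{theorem:main}
Let $Q$ be a quiver, $\dd$ a dimension vector and $\theta$ a stability parameter, over
an algebraically closed field of any characteristic. For all $i,j\in Q_0$,
\[
  \HH^q(\M^{\theta\st},\cE_{i,j})=0\qquad\text{for }1\leq q\leq c-2.
\]
\end{alphatheorem}

Loops and oriented cycles are allowed. If $\dd$ is $\theta$-coprime then $c=\infty$, so
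the theorem contains the vanishing results of \cite{BBFPR,BP}. For every finite
$c\geq2$ the bound is optimal, already for acyclic quivers
(Example~\ref{example:cone}).

Theorem~\ref{theorem:main} comes from a statement on the whole of $\M^\theta$. Call
$\dd$ \emph{special} if $\dd=2\dd_0$ and $\langle\dd_0,\dd_0\rangle=-1$ for the Euler
form. This is the quiver counterpart of bundles of rank two and even degree on a curve
of genus two. If stable representations exist, it forces $\dim\M^\theta=5$ and $c=1$.

\begin{alphatheorem}\label{theorem:CM}
Assume that $\M^{\theta\st}\neq\emptyset$ and that $\dd$ is not special. Then
$\cE_{i,j}$ extends to a maximal Cohen--Macaulay sheaf $\cF_{i,j}$ on $\M^\theta$
with $\HH^{\geq1}(\M^\theta,\cF_{i,j})=0$.
\end{alphatheorem}

Both results rest on a vanishing theorem for the stack $[R^\theta/G]$ of semistable
representations, in which a twist is allowed. A stability parameter $\zeta$ defines a
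line bundle $L(\zeta)$ on this stack. We call $\zeta$ \emph{$\theta$-nef} if every
$\theta$-semistable representation of dimension vector $\dd$ is $\zeta$-semistable.
Write $U_i$ for the tautological bundles on the stack.

\begin{alphatheorem}\label{theorem:stack}
For all $Q$, $\dd$ and $\theta$, all $\theta$-nef $\zeta$ and all $i,j\in Q_0$,
\[
  \HH^{\geq1}\bigl([R^\theta/G],U_i^\vee\otimes U_j\otimes L(\zeta)\bigr)=0.
\]
\end{alphatheorem}

As in \cite{BBFPR}, the tool is Teleman quantization \cite{Teleman,HL}. For $\zeta=0$
and amply stable $\dd$ in characteristic zero, Theorem~\ref{theorem:stack} follows
from the inequality proved in \cite{BP}. That inequality fails when there are unstable
divisors. We remove these divisors first, and quantize on their complement, which is
still affine. This is done in Section~\ref{section:teleman}.

The twist is what leads to Theorem~\ref{theorem:CM}. In
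Section~\ref{subsection:CM} we move $\theta$ slightly, so that the canonical bundle
becomes nef relative to $\M^\theta$, and then pass to a smooth model in the sense of
Engel and Reineke \cite{ER}. There Theorem~\ref{theorem:stack} controls both the
bundle and its Serre dual, and Grothendieck duality gives the Cohen--Macaulay property.

There are three applications.

\paragraph{Schofield's conjecture}
Schofield conjectured that the universal representation is a partial tilting bundle
whenever $Q$ is acyclic and $\M^{\theta\st}$ is projective; see
\cite[Conjecture~B]{BBFPR}. Altmann and Hille \cite{AH} treated thin dimension vectors
with the canonical stability, and \cite{BBFPR,BP} treat the amply stable case in
characteristic zero. The conjecture is an instance of the case $c=\infty$ of
Theorem~\ref{theorem:main}.

\begin{alphacorollary}\label{corollary:schofield}
If $\M^{\theta\st}$ is non-empty and projective, then $\dd$ is indivisible and
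$\Ext^{\geq1}(\cU,\cU)=0$, in every characteristic.
\end{alphacorollary}

Schofield also predicted that $\cU$ is a direct summand of a tilting bundle. That
statement is not proved here.

\paragraph{Trace rings}
The trace ring of $g$ generic $n\times n$ matrices is the ring of $\GL_n$-equivariant
polynomial maps $\Mat_n^g\to\Mat_n$. Van den Bergh showed that it is Cohen--Macaulay
in characteristic zero \cite{VdB89}, and then gave a numerical criterion for general
modules of covariants \cite{VdB91}. In positive characteristic the ring of invariants
itself is Cohen--Macaulay by Hashimoto \cite{Hashimoto}. We extend the theorem on trace
rings to all quivers and all characteristics. Let $\pi\colon R^\theta\to\M^\theta$ be
the quotient map.

\begin{alphacorollary}\label{corollary:trace}
If $\dd$ is amply $\theta$-stable, then the sheaves of covariants
$\pi_*(U_i^\vee\otimes U_j)^G$ are maximal Cohen--Macaulay. In particular, for
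$(g-1)(n-1)\geq2$ the trace ring of $g$ generic $n\times n$ matrices is a
Cohen--Macaulay module over the ring of invariants, in every characteristic.
\end{alphacorollary}

\paragraph{Rigidity}
The smooth projective moduli spaces considered in \cite{BBFPR,BP} are infinitesimally
rigid. Singular quiver moduli need not be, as the nodal quadric threefold is one of
them. Altmann and van Straten \cite{AvS} studied the deformations of a class of
singular toric quiver moduli. The next result says that only singularities in
codimension three can destroy rigidity. We write $\T_X=\mathcal{H}om(\Omega_X,\cO_X)$.

\begin{alphacorollary}\label{corollary:rigidity}
Assume that $\M^{\theta\st}\neq\emptyset$, that $\dd$ is not special, and that some
$d_i$ is non-zero in the ground field. Then $X=\M^\theta$ is smooth in codimension two
and
\[
  \HH^{\geq1}(X,\T_X)=0.
\]
If $X$ is smooth in codimension three, then every first-order deformation of $X$ is
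trivial.
\end{alphacorollary}

The quadric shows that ``three'' cannot be replaced by ``two''. In characteristic zero,
smoothness in codimension two also follows from the classification of local quiver
settings in \cite{BLV}. We make no claim on rigidity for special $\dd$, or when the
characteristic divides every $d_i$.

\section{Moduli spaces of quiver representations}
\label{section:moduli}
We work over an algebraically closed field $\kk$ of arbitrary characteristic. Let $Q$
be a finite quiver, with source and target maps $s,t\colon Q_1\to Q_0$, and let
$0\neq\dd\in\mathbb{N}^{Q_0}$. A \emph{subdimension vector} is a vector $\ee$ with
$0\leq\ee\leq\dd$, and $|\ee|=\sum_ie_i$. The Euler form is
$\langle\alpha,\beta\rangle=\sum_i\alpha_i\beta_i-\sum_a\alpha_{s(a)}\beta_{t(a)}$.
The representation variety and the base change group are
\[
  R=\bigoplus_{a\in Q_1}\Hom(\kk^{d_{s(a)}},\kk^{d_{t(a)}}),
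  \qquad G=\prod_{i\in Q_0}\GL_{d_i}.
\]
The scalars $\Gm\subset G$ act trivially on $R$.

\paragraph{Semistable representations}
A \emph{stability parameter} is a linear form $\theta\colon\mathbb{Z}^{Q_0}\to\mathbb{Z}$
with $\theta(\dd)=0$. We evaluate it on representations through their dimension
vectors. A representation $V$ with $\theta(V)=0$ is \emph{$\theta$-semistable} if
$\theta(A)\leq0$ for all subrepresentations $A$, and \emph{$\theta$-stable} if the
inequality is strict for $A\neq0,V$. This defines open subsets
$R^{\theta\st}\subset R^\theta\subset R$.

Let $L(\theta)$ be the character $\prod_i\det(g_i)^{-\theta_i}$ of $G$, and let
$\mathrm{SI}_\theta=(\kk[R]\otimes L(\theta))^G$ be the space of semi-invariants of
weight $\theta$. We use the following standard facts; see \cite{King,Reineke03}.
\begin{itemize}
\item $R^\theta$ is the union of the sets $R_f=\{f\neq0\}$ with
  $f\in\mathrm{SI}_{n\theta}$ and $n\geq1$. If it is non-empty, then
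  $\M^\theta=\Proj\bigoplus_{n\geq0}\mathrm{SI}_{n\theta}$ is irreducible, normal, and
  projective over $\Spec\kk[R]^G$. The map $\pi\colon R^\theta\to\M^\theta$ is a
  surjective categorical quotient, and $\pi^{-1}(D_+(f))=R_f$.
\item Two semistable representations have the same image if and only if they have the
  same stable Jordan--H\"older factors. Thus the points of $\M^\theta$ correspond to
  direct sums of stable representations.
\item $R^{\theta\st}\to\M^{\theta\st}$ is a principal $G/\Gm$-bundle. If non-empty,
  $\M^{\theta\st}$ is smooth of dimension $1-\langle\dd,\dd\rangle$.
\end{itemize}

\paragraph{Equivariant bundles}
We identify a finite-dimensional $G$-module with the trivial equivariant bundle that it
defines on $R$, and write $\HH_G^q(Y,-)$ for the cohomology of the stack $[Y/G]$. Let
$U_i=\kk^{d_i}$ be the standard module of the $i$th factor, and put
\[
  E_{i,j}=U_i^\vee\otimes U_j,\qquad
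  E=\bigoplus_{i,j}E_{i,j}=\End\Bigl(\bigoplus_iU_i\Bigr).
\]
Note that $E\cong E^\vee$, and that $R=\bigoplus_aE_{s(a),t(a)}$ as a $G$-module. A
module $F$ on which the scalars act trivially descends to a bundle on
$\M^{\theta\st}$, whose cohomology is $\HH_G^\bullet(R^{\theta\st},F)$. By definition
$\cE_{i,j}$ is the descent of $E_{i,j}$. For the canonical stability parameter
$\theta_\can=\langle\dd,-\rangle-\langle-,\dd\rangle$, taking determinants arrow by
arrow gives
\begin{equation}\label{equation:canonical}
  \det R^\vee=L(-\theta_\can).
\end{equation}

In positive characteristic the following lemma replaces linear reductivity.

\begin{lemma}\label{lemma:affine}
Let $f$ be a non-zero semi-invariant and $\zeta$ a stability parameter. Then
$\HH_G^{\geq1}(R_f,E\otimes L(\zeta))=0$.
\end{lemma}

\begin{proof}
As $R_f$ is affine, this is the rational cohomology of the $G$-module
$\kk[R_f]\otimes E\otimes L(\zeta)$. This module is a direct limit of twists of
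$\kk[R]\otimes E$ by characters. Now $\kk[R]$ has a good filtration \cite{Donkin}, and
$U_i^\vee$, $U_j$ and the characters are induced modules. A tensor product of modules
with a good filtration has a good filtration \cite[II.4.21]{Jantzen}, and hence no
higher cohomology \cite[II.4.13]{Jantzen}. Finally, cohomology commutes with direct
limits.
\end{proof}

\paragraph{Changing the stability parameter}
A \emph{perturbation of $\alpha$ by $\beta$}, for stability parameters $\alpha$ and
$\beta$, is a parameter $\gamma=N\alpha+\beta$, where $N$ is an integer with
$N>2|\beta(\ee)|$ for all subdimension vectors $\ee$. Comparing the values of $\gamma$
on subdimension vectors then amounts to comparing the values of $(\alpha,\beta)$
lexicographically. In particular $\gamma(\ee)=0$ if and only if
$\alpha(\ee)=\beta(\ee)=0$, and
\begin{equation}\label{equation:perturbation}
  R^{\alpha\st}\subset R^{\gamma\st}\subset R^\gamma\subset R^\alpha.
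\end{equation}

\begin{lemma}\label{lemma:nef}
Assume that $\emptyset\neq R^\theta\subset R^\zeta$.
\begin{enumerate}
\item For all $N\geq0$ we have $R^{N\zeta+\theta}=R^\theta$.
\item If $f\in\mathrm{SI}_\zeta$ has no zero on $R^\theta$, then $R^\zeta=R_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Whenever $\emptyset\neq R^\theta\subset R^\gamma$, the induced map
$\M^\theta\to\M^\gamma$ is dominant. It is proper, because both spaces are projective
over $\Spec\kk[R]^G$. So it is surjective.

For (1), put $\gamma=N\zeta+\theta$. Clearly $R^\theta\subset R^\gamma$. Let
$V\in R^\gamma$. By surjectivity, some $V'\in R^\theta$ has the same Jordan--H\"older
factors as $V$ with respect to $\gamma$. Each term $A$ of the Jordan--H\"older
filtration of $V'$ satisfies $\gamma(A)=0$, $\zeta(A)\leq0$ and $\theta(A)\leq0$, so
$\theta(A)=0$. Hence the factors are $\theta$-semistable. So is $V$, which is an
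iterated extension of them.

For (2), the image of $\M^\theta\to\M^\zeta$ lies in $D_+(f)$. Therefore
$D_+(f)=\M^\zeta$.
\end{proof}

\section{Teleman quantization in arbitrary characteristic}
\label{section:teleman}
In \cite{BBFPR} quantization is applied to the Harder--Narasimhan stratification of
\cite{Reineke03}. For us it is enough to remember a single step of the
Harder--Narasimhan filtration. We give full proofs, since we need the results in
positive characteristic.

\subsection{The two-step stratification}
Fix a stability parameter $\theta$.

\begin{lemma}\label{lemma:torsion}
Among the subrepresentations of a representation $V$ on which $\theta$ is maximal
there is a smallest one, denoted $V^+$. A subrepresentation $A$ equals $V^+$ if and
only if $\theta>0$ on all non-zero quotients of $A$ and $\theta\leq0$ on all
subrepresentations of $V/A$. Moreover $\Hom(V^+,V/V^+)=0$.
\end{lemma}

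\begin{proof}
Since $\theta(A\cap B)+\theta(A+B)=\theta(A)+\theta(B)$, an intersection of maximizers
is a maximizer. So $V^+$ exists, and it clearly satisfies the two conditions. If $A$
satisfies them, then every subrepresentation $B$ has
\[
  \theta(B)=\theta(A\cap B)+\theta((A+B)/A)\leq\theta(A),
\]
with equality only if $A\subset B$. Hence $A=V^+$. The image of a non-zero map
$V^+\to V/V^+$ would have both $\theta>0$ and $\theta\leq0$.
\end{proof}

Both conditions are preserved by extensions, so $V\mapsto V^+$ commutes with direct sums.

\begin{definition}
The \emph{stratum} $S_\ee\subset R$ consists of the $V$ for which $V^+$ has dimension
vector $\ee$. We put $N_\ee=-\langle\ee,\dd-\ee\rangle$.
\end{definition}

Thus $S_0=R^\theta$, and $\theta(\ee)>0$ for all other non-empty strata.

Split $\kk^{d_i}=\kk^{e_i}\oplus\kk^{d_i-e_i}$. Let $\lambda_\ee\colon\Gm\to G$ act with
weight $1$ on the first summands and with weight $0$ on the second ones. Let
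$P\subset G$ and $R^+\subset R$ consist of the elements which preserve the first
summands, and let $p\colon R^+\to R^0$ be the projection onto the block diagonal part.
The $\lambda_\ee$-weights of $\ker p$, $R^0$ and $R/R^+$ are $1$, $0$ and $-1$.

The smooth variety $G\times^PR^+$ parametrizes pairs $(V,A)$ in which $A\subset V$ is a
subrepresentation of dimension vector $\ee$. Its dimension is $\dim R-N_\ee$, and
$\phi\colon G\times^PR^+\to R$ is proper. So the image $C_\ee$ of $\phi$ is closed, and
\begin{equation}\label{equation:Ce}
  \codim_RC_\ee\geq N_\ee.
\end{equation}

\begin{proposition}\label{proposition:strata}
The non-empty strata other than $S_0$ can be listed as $S_{\ee^1},S_{\ee^2},\dots$ in
such a way that $S_{\ee^1}\cup\dots\cup S_{\ee^k}$ is closed for each $k$. Each such
stratum $S_\ee$ is smooth of codimension $N_\ee$, and
$S_\ee\cong G\times^Pp^{-1}(Z)$ for an open subset $Z\subset R^0$. Its normal bundle
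has pure $\lambda_\ee$-weight $-1$ along $Z$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:torsion}, $V^+$ is the unique subrepresentation whose dimension
vector maximizes $(\theta(\ee),-|\ee|)$ lexicographically. List the strata so that this
pair is non-increasing. A point of $C_{\ee^k}$ lies in $S_{\ee^k}$ or in a stratum with
a strictly larger pair. Hence
$S_{\ee^1}\cup\dots\cup S_{\ee^k}=C_{\ee^1}\cup\dots\cup C_{\ee^k}$ is closed. Call its
complement $Y_k$.

Let $\ee=\ee^k$. The open set $\phi^{-1}(Y_{k-1})$ consists of the pairs $(V,A)$ with
$A=V^+$. This condition depends only on $A$ and $V/A$, so the open set has the form
$G\times^Pp^{-1}(Z)$. It maps properly and injectively to $Y_{k-1}$, with image
$S_\ee$. The tangent space to the fiber of $\phi$ at $(V,A)$ is $\Hom(A,V/A)$, see
\cite[\S3]{Schofield}, and this vanishes when $A=V^+$. The map is therefore a closed
immersion. The normal space at a point of $Z$ is a quotient of $R/R^+$, which gives the
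last claim.
\end{proof}

\begin{lemma}\label{lemma:union}
If $\theta$ is a perturbation of $\alpha$, then $R^\alpha$ is the union of the strata
$S_\ee$ for $\theta$ with $\alpha(\ee)=0$.
\end{lemma}

\begin{proof}
A subrepresentation which maximizes $\theta$ also maximizes $\alpha$. So $V$ is
$\alpha$-semistable if and only if $\alpha(V^+)=0$.
\end{proof}

\subsection{Quantization and weights}
The next proof is the local cohomology argument of \cite{Teleman,HL}, arranged so that
it does not depend on the characteristic.

\begin{proposition}\label{proposition:quantization}
Let $Y\subset R$ be an open union of strata which contains $R^\theta$, and let $F$ be a
finite-dimensional $G$-module. Assume that for every non-empty stratum $S_\ee\subset Y$
with $\ee\neq0$ the $\lambda_\ee$-weights of $F$ are smaller than $N_\ee$. Then
\[
  \HH_G^q(Y,F)\cong\HH_G^q(R^\theta,F)\qquad\text{for all }q.
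\]
\end{proposition}

\begin{proof}
Remove the strata from $Y$ in the order of Proposition~\ref{proposition:strata}. It
suffices to show that the equivariant cohomology with supports in $S=S_\ee$ vanishes,
where $S$ is closed in the open set that remains. Since $S$ is smooth, the only
non-zero local cohomology sheaf is $\mathcal{H}^{N_\ee}_S(F)$. Filtering it by the
order of the pole gives an exhaustive equivariant filtration with quotients
\[
  \mathcal{G}_n=F\otimes\det\mathcal{N}\otimes(\Sym^n\mathcal{N}^\vee)^\vee,\qquad n\geq0,
\]
where $\mathcal{N}$ is the normal bundle of $S$. By assumption and
Proposition~\ref{proposition:strata}, the weights of $\mathcal{G}_n|_Z$ are negative. As $p$ is
affine,
\[
  \HH_G^\bullet(S,\mathcal{G}_n)=\HH_P^\bullet(p^{-1}(Z),\mathcal{G}_n)
  =\HH_P^\bullet(Z,p_*\mathcal{G}_n).
\]
The coordinates on the fibers of $p$ have weight $-1$, so all weights of
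$p_*\mathcal{G}_n$ are negative.

Let $P^{\mathrm{u}}$ be the unipotent radical of $P$, and put
$H=P^{\mathrm{u}}\rtimes\lambda_\ee(\Gm)$. This subgroup is normal in $P$ and acts
trivially on $Z$. By the Hochschild--Serre spectral sequence it remains to show that
$\HH^\bullet(H,B)=0$ for every $H$-module $B$ with negative weights. This cohomology
is computed by the weight zero part of the Hochschild complex
$B\otimes\kk[P^{\mathrm{u}}]^{\otimes\bullet}$. Conjugation by $\lambda_\ee$ has weight
$1$ on the vector group $P^{\mathrm{u}}$, so the weights of $\kk[P^{\mathrm{u}}]$ are at
most $0$. The weight zero part is therefore zero.
\end{proof}

The weights that we need follow directly from the definitions and
\eqref{equation:canonical}.

\begin{lemma}\label{lemma:weights}
The $\lambda_\ee$-weights of $E$ lie in $\{-1,0,1\}$. The weight of $L(\zeta)$ is
$-\zeta(\ee)$, and that of $\det R^\vee$ is
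$\theta_\can(\ee)=N_\ee+\langle\dd-\ee,\ee\rangle$.\qed
\end{lemma}

\subsection{Vanishing on the stack}
\begin{proof}[Proof of Theorem~\ref{theorem:stack}]
We may assume that $R^\theta\neq\emptyset$. Let $f\in\kk[R]$ be an equation for the
union of the divisorial components of $R\setminus R^\theta$, with $f=1$ if there are
none. These components are stable under the connected group $G$, and the units of
$\kk[R]$ are constant. So $f$ is a semi-invariant, say of weight $\sigma$. We have
$\sigma(\dd)=0$ because the scalars act trivially. As
$R^\theta\subset R_f\subset R^\sigma$, Lemma~\ref{lemma:nef}(2) gives $R^\sigma=R_f$.

Let $\theta_1$ be a perturbation of $\zeta$ by $\theta$, and let $\theta_2$ be a
perturbation of $\sigma$ by $\theta_1$. Two applications of Lemma~\ref{lemma:nef}(1)
give $R^{\theta_2}=R^{\theta_1}=R^\theta$. We stratify $R$ using $\theta_2$. By
Lemma~\ref{lemma:union}, $R_f$ is the union of the strata with $\sigma(\ee)=0$.

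Let $S_\ee\subset R_f$ be non-empty, with $\ee\neq0$. Then
$\theta_1(\ee)=\theta_2(\ee)>0$, and hence $\zeta(\ee)\geq0$. By
Lemma~\ref{lemma:weights}, the weights of $E\otimes L(\zeta)$ are at most $1$. On the
other hand $R_f\setminus R^\theta$ has codimension at least two by the choice of $f$,
so $N_\ee=\codim S_\ee\geq2$. Proposition~\ref{proposition:quantization} gives
\[
  \HH_G^q(R^\theta,E\otimes L(\zeta))\cong\HH_G^q(R_f,E\otimes L(\zeta)),
\]
and for $q\geq1$ this vanishes by Lemma~\ref{lemma:affine}.
\end{proof}

The bound $N_\ee\geq2$ in the absence of unstable divisors is the two-step analogue of
the key step in \cite{BP}.

\section{Main theorem and applications}
Throughout this section we assume that $R^{\theta\st}\neq\emptyset$, and we write
\[
  \dd=m\dd_0\text{ with $\dd_0$ indivisible},\qquad g=1-\langle\dd_0,\dd_0\rangle.
\]
Thus $\dd$ is special if and only if $(m,g)=(2,2)$. We also fix a stability parameter
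$\xi$ which is non-zero on all subdimension vectors that are not multiples of $\dd_0$.
It exists because only finitely many hyperplanes have to be avoided. Perturbations by
such parameters are also used in \cite{Reineke17}.

\subsection{Divisible dimension vectors}
The following is well known, cf.~\cite{Schofield}. We include a proof which works in
every characteristic.

\begin{lemma}\label{lemma:divisible}
If $m\geq2$, then $g\geq2$ and $c\leq(m-1)(m(g-1)-1)$. In particular $c=1$ if $\dd$ is
special. If $\dd$ is not special, then
\begin{equation}\label{equation:ab}
  ab(g-1)\geq2\qquad\text{for all $a,b\geq1$ with $a+b=m$.}
\end{equation}
\end{lemma}

\begin{proof}
First let $\alpha$ be any stability parameter with $R^\alpha\neq\emptyset$. We claim
that $\alpha$-semistable representations of dimension vector $\dd_0$ exist. If not,
some stratum $S_\ee$ for $\dd_0$ and $\alpha$, with $\ee\neq0$, has codimension zero,
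so $\langle\ee,\dd_0-\ee\rangle=0$. For $V\in S_\ee$, the representation $V^{\oplus m}$
lies in the stratum $S_{m\ee}\subset R$. This stratum has codimension
$-m^2\langle\ee,\dd_0-\ee\rangle=0$, which contradicts $R^\alpha\neq\emptyset$.

By \eqref{equation:perturbation} the claim applies to perturbations $N\theta\pm\xi$. So
a general representation of dimension vector $\dd_0$ is semistable for both. Its proper
non-zero subrepresentations $A$ satisfy $N\theta(A)\leq-|\xi(A)|<0$, so it is
$\theta$-stable. Hence $\M^{\theta\st}(Q,\dd_0)$ has dimension $g$.

For $m\geq2$, direct sums give a map
$\M^{\theta\st}(Q,\dd_0)^m\to\M^\theta\setminus\M^{\theta\st}$ with finite fibers.
Therefore
\[
  1\leq c\leq1+m^2(g-1)-mg=(m-1)(m(g-1)-1).
\]
This forces $g\geq2$, and the remaining statements follow.
\end{proof}

\subsection{The Cohen--Macaulay extension and cohomology vanishing}
\label{subsection:CM}
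Put $X=\M^\theta$. After replacing $\theta$ by a positive multiple, we may assume that
$L(\theta)$ descends to an ample line bundle $\cO_X(1)$.

\paragraph{A smooth model}
Let $\zeta=n_0\theta-\theta_\can$ be a perturbation of $\theta$ by $-\theta_\can$, and
let $\theta'$ be a perturbation of $\zeta$ by $\xi$. Then:
\begin{itemize}
\item[(a)] $R^{\theta\st}\subset R^{\theta'\st}\subset R^{\theta'}\subset R^\zeta\subset R^\theta$;
\item[(b)] $n\theta-\theta_\can=\zeta+(n-n_0)\theta$ is $\theta'$-nef for $n\geq n_0$;
\item[(c)] the subdimension vectors on which $\theta'$ vanishes are the $a\dd_0$ with
  $0\leq a\leq m$.
\end{itemize}
Put $X'=\M^{\theta'}$. By (a) there is a projective morphism $\nu\colon X'\to X$, which
is an isomorphism over $\M^{\theta\st}$.

Next we frame, following \cite{ER}. Let $\widehat Q$ be obtained from $Q$ by adding a
vertex $\infty$ and one arrow $\infty\to i$ for each $i\in Q_0$. Put
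$\widehat\dd=(1,\dd)$. The representation variety is $\widehat R=R\times W$ with
$W=\bigoplus_i\Hom(\kk,\kk^{d_i})$, and the group is $\widehat G=\Gm\times G$. We extend
stability parameters from $Q$ by zero, so that
$\widehat R^{\theta'}=R^{\theta'}\times W$ and $\widehat R^\theta=R^\theta\times W$.
Let $\widehat\theta$ be a perturbation of $\theta'$ by
\[
  \tau(x,\ee)=x|\dd|-|\ee|.
\]
The form $\tau$ vanishes on no subdimension vector except $0$ and $\widehat\dd$. Hence
$\widehat\theta$-semistability implies $\widehat\theta$-stability.

If $V$ is $\theta'$-stable, then $(V,w)$ is $\widehat\theta$-stable exactly when
$w\neq0$. So $\widehat X=\M^{\widehat\theta}(\widehat Q,\widehat\dd)$ is non-empty, and
it is smooth of dimension $\dim X+r$, where $r=|\dd|-1$. Forgetting $w$ gives morphisms
\[
  \rho\colon\widehat X\xrightarrow{\ \rho'\ }X'\xrightarrow{\ \nu\ }X.
\]
They are projective, since $\kk[\widehat R]^{\widehat G}=\kk[R]^G$. Over
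$\M^{\theta'\st}$ the morphism $\rho'$ is the fiber bundle with fiber
$\mathbb{P}(W)\cong\mathbb{P}^r$ associated to $R^{\theta'\st}\to\M^{\theta'\st}$.

Let $F$ be a direct summand of a finite sum of copies of the $G$-module $E$. We write
$\widehat F$ for its descent to $\widehat X$, and define
\[
  \Phi(F)=\rho_*\widehat F,\qquad\cF_{i,j}=\Phi(E_{i,j}).
\]
By the projection formula,
\begin{equation}\label{equation:restriction}
  \text{$\rho'_*\widehat F$ restricts on $\M^{\theta'\st}$ to the descent of $F$.}
\end{equation}
In particular $\cF_{i,j}$ extends $\cE_{i,j}$.

We compute higher direct images by Serre vanishing: for a coherent sheaf $\mathcal{G}$
on $\widehat X$, we have $\mathrm{R}^q\rho_*\mathcal{G}=0$ if and only if
$\HH^q(\widehat X,\mathcal{G}\otimes\rho^*\cO_X(n))=0$ for all $n\gg0$.

\begin{lemma}\label{lemma:direct-image}
We have $\mathrm{R}^{\geq1}\rho_*\widehat E=0$, and $\HH^{\geq1}(X,\Phi(E)(n))=0$ for all
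$n\geq0$.
\end{lemma}

\begin{proof}
For $n\geq0$ the parameter $n\theta$ is $\widehat\theta$-nef.
Theorem~\ref{theorem:stack} for $\widehat Q$ gives
$\HH^{\geq1}(\widehat X,\widehat E\otimes\rho^*\cO_X(n))=0$. Taking $n\gg0$ proves the
first claim. The second then follows from the Leray spectral sequence.
\end{proof}

\begin{lemma}\label{lemma:dual-direct-image}
If $\dd$ is not special, then
$\mathrm{R}^q\rho_*(\widehat E\otimes\omega_{\widehat X})=0$ for $q\neq r$.
\end{lemma}

\begin{proof}
The adjoint representation of $\widehat G/\Gm$ has trivial determinant, so
$\omega_{\widehat X}$ is the descent of $\det\widehat R^\vee$. We thus need the
cohomology on $\widehat R^{\widehat\theta}$ of
\[
  F_n=E\otimes\det\widehat R^\vee\otimes L(n\theta)
     =E\otimes L(n\theta-\theta_\can)\otimes\det W^\vee,\qquad n\geq n_0.
\]
Stratify $\widehat R$ using $\widehat\theta$. By Lemma~\ref{lemma:union}, the set
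$R^{\theta'}\times W$ is a union of strata. The unstable ones among them have
$\theta'(\widehat\ee)=0$ and $\tau(\widehat\ee)>0$. By (c) this means
$\widehat\ee=(1,a\dd_0)$ with $0\leq a<m$. The stratum with $a=0$ is
$R^{\theta'}\times\{0\}$. Hence
\[
  Y=R^{\theta'}\times(W\setminus\{0\})
\]
is an open union of strata containing $\widehat R^{\widehat\theta}$, and its unstable
strata have $a\geq1$ and $b=m-a\geq1$.

For these strata $\theta(\widehat\ee)=0$, and
$\langle\widehat\dd-\widehat\ee,\widehat\ee\rangle=-ab(g-1)$ because no arrow ends in
$\infty$. By Lemma~\ref{lemma:weights} and \eqref{equation:ab}, the weights of $F_n$
are at most
\[
  1+N_{\widehat\ee}-ab(g-1)<N_{\widehat\ee}.
\]
Proposition~\ref{proposition:quantization} therefore allows us to compute on $Y$.

The quotient of $Y$ by the factor $\Gm$ at $\infty$ is
$R^{\theta'}\times\mathbb{P}(W)$, and $\det W^\vee$ descends $G$-equivariantly to
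$\omega_{\mathbb{P}(W)}$. The cohomology of this line bundle is the trivial module in
degree $r$. We obtain
\[
  \HH^q(\widehat X,\widehat E\otimes\omega_{\widehat X}\otimes\rho^*\cO_X(n))
  \cong\HH^q_{\widehat G}(Y,F_n)
  \cong\HH_G^{q-r}(R^{\theta'},E\otimes L(n\theta-\theta_\can)).
\]
By (b) and Theorem~\ref{theorem:stack}, this is zero for $q\neq r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:CM}]
Let $\omega_X^\bullet$ be the dualizing complex of $X$. By
Lemma~\ref{lemma:direct-image}, Grothendieck duality and the self-duality of $E$,
\[
  \mathbf{R}\mathcal{H}om(\Phi(E),\omega_X^\bullet)
  \cong\mathbf{R}\rho_*(\widehat E\otimes\omega_{\widehat X})[\dim X+r].
\]
By Lemma~\ref{lemma:dual-direct-image} the right-hand side is concentrated in degree
$-\dim X$. By local duality, $\Phi(E)$ is maximal Cohen--Macaulay. It has no higher
cohomology by Lemma~\ref{lemma:direct-image}. Both properties pass to all the sheaves
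$\Phi(F)$, and in particular to $\cF_{i,j}$.
\end{proof}

Let $\cF$ be a maximal Cohen--Macaulay sheaf on $X$, and let $Z\subset X$ be closed.
The local cohomology sheaves $\mathcal{H}^q_Z(\cF)$ vanish for $q<\codim Z$. If
$\cF$ has no higher cohomology, the long exact sequence of local cohomology gives
\begin{equation}\label{equation:depth}
  \HH^q(X\setminus Z,\cF)\cong\HH_Z^{q+1}(X,\cF)=0
  \qquad\text{for }1\leq q\leq\codim Z-2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
There is nothing to prove if $\M^{\theta\st}$ is empty. The same holds if $\dd$ is
special, as then $c=1$ by Lemma~\ref{lemma:divisible}. In all other cases apply
\eqref{equation:depth} to $\cF_{i,j}$ and $Z=X\setminus\M^{\theta\st}$.
\end{proof}

\begin{remark}\label{remark:sharp}
Let $2\leq c<\infty$ and $d_id_j\neq0$. By Lemma~\ref{lemma:direct-image} the same
proof applies to $\cE_{i,j}(n)$ for all $n\geq0$. It also identifies the next group:
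\[
  \HH^{c-1}(\M^{\theta\st},\cE_{i,j}(n))\cong\HH^0(X,\mathcal{H}^c_Z(\cF_{i,j})(n)).
\]
By Grothendieck's non-vanishing theorem, the quasi-coherent sheaf
$\mathcal{H}^c_Z(\cF_{i,j})$ is non-zero at the generic point of a component of $Z$ of
codimension $c$. So the group is always non-zero for $n\gg0$. If $Z$ is finite, it is
non-zero for $n=0$.
\end{remark}

\begin{example}\label{example:cone}
Let $Q$ have arrows $x_1,\dots,x_a\colon1\to2$, arrows $y_1,\dots,y_b\colon2\to3$ and one
arrow $z\colon1\to3$, where $a,b\geq1$. Take $\dd=(1,1,1)$ and $\theta=(1,0,-1)$. The
ring $\bigoplus_n\mathrm{SI}_{n\theta}$ is generated by $z$ and the products $x_ky_l$.
So $X$ is the projective cone over the Segre variety
$\mathbb{P}^{a-1}\times\mathbb{P}^{b-1}$. A representation is stable if and only if
$x\neq0$ and $y\neq0$. Hence the boundary is the vertex of the cone, and $c=a+b-1$. If
$c\geq2$, then $\HH^{c-1}(\M^{\theta\st},\cE_{i,j})\neq0$ by Remark~\ref{remark:sharp}.
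\end{example}

\subsection{Schofield's conjecture and trace rings}
\begin{proof}[Proof of Corollary~\ref{corollary:schofield}]
The subset $\M^{\theta\st}$ is open and closed in the irreducible variety $X$, so
$c=\infty$. By Lemma~\ref{lemma:divisible} we have $m=1$, so $\cU$ exists
\cite[Proposition~5.3]{King}. Theorem~\ref{theorem:main} shows that
$\Ext^q(\cU,\cU)=\bigoplus_{i,j}\HH^q(X,\cE_{i,j})$ vanishes for $q\geq1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:trace}]
A prime divisor in the normal variety $X$ is generically Cartier, so its preimage
under $\pi$ contains a divisor. Ample stability thus forces $c\geq2$, and $\dd$ is not
special. Let $\iota\colon\M^{\theta\st}\to X$ be the inclusion. Pullback and
restriction of invariant sections give injections
\[
  (\pi_*E_{i,j})^G\hookrightarrow\cF_{i,j}\hookrightarrow\iota_*\cE_{i,j}.
\]
The composition is surjective, because sections of $E_{i,j}$ extend over
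$R^\theta\setminus R^{\theta\st}$, which has codimension at least two. So
$(\pi_*E_{i,j})^G=\cF_{i,j}$, and Theorem~\ref{theorem:CM} applies.

For the trace ring take the quiver with one vertex and $g$ loops, with $\dd=n$ and
$\theta=0$. By \eqref{equation:Ce} the non-simple representations have codimension at
least $(g-1)(n-1)$.
\end{proof}

\subsection{Rigidity}
Assume that $\dd$ is not special, and keep the notation of
Section~\ref{subsection:CM}. The smooth locus $X^\sm$ can be larger than
$\M^{\theta\st}$, as Example~\ref{example:cone} with $b=1$ shows. We first prove that it
nevertheless parametrizes stable representations, for the parameter $\theta'$.

\begin{proposition}\label{proposition:smooth-locus}
The singular locus of $X$ has codimension at least three. The morphism $\nu$ is an
isomorphism over $X^\sm$, and $\nu^{-1}(X^\sm)\subset\M^{\theta'\st}$.
\end{proposition}

\begin{proof}
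\emph{Step 1: $X'\setminus\M^{\theta'\st}$ has codimension at least three.}
By (c), a point of this set is a sum of $\ell\geq2$ stable representations of dimension
vectors $a_1\dd_0,\dots,a_\ell\dd_0$. For fixed $a_1,\dots,a_\ell$, these points have
codimension at least
\[
  1+m^2(g-1)-\sum_k\bigl(1+a_k^2(g-1)\bigr)=1-\ell+2(g-1)\sum_{k<l}a_ka_l.
\]
For $\ell=2$ this is at least $3$ by \eqref{equation:ab}. For $\ell\geq3$ it is at least
$(\ell-1)^2$, since $g\geq2$.

\emph{Step 2: $\nu$ contracts no divisor.}
Suppose that $D\subset X'$ is a prime divisor with $\codim\nu(D)\geq2$. It meets
$\M^{\theta'\st}$ by Step~1. The closure in $R$ of the preimage of
$D\cap\M^{\theta'\st}$ is a prime divisor, given by an irreducible semi-invariant $h$.
The form $\mathrm{d}h/h$ is an invariant section of
$R^\vee=\bigoplus_aE_{t(a),s(a)}$ over $R_h$. All zeros of $h$ in $R^{\theta'}$ map to
$D$, so this form defines a section of $\Phi(R^\vee)$ over $X\setminus\nu(D)$.

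As $\Phi(R^\vee)$ is maximal Cohen--Macaulay, the section extends to $X$. Thus
$\mathrm{d}h/h$ is regular on $\widehat R^{\widehat\theta}$, and hence on
$R^{\theta'\st}$, where $h$ has zeros. So $h$ divides all its partial derivatives, and
these must vanish. This is impossible for an irreducible polynomial over an
algebraically closed field.

\emph{Step 3: the locus where $\nu$ is an isomorphism.}
Let $Z_1\subset X$ be the locus over which $\nu$ is not an isomorphism. By Zariski's
main theorem the fibers over $Z_1$ have positive dimension. So $\codim Z_1\geq3$ by
Step~2. The variety $X$ is smooth outside $Z_1\cup\nu(X'\setminus\M^{\theta'\st})$,
which proves the first claim. The exceptional locus of a birational morphism to a
smooth variety has pure codimension one. Hence Step~2 also shows that $\nu$ is an
isomorphism over $X^\sm$.

\emph{Step 4: smooth points are $\theta'$-stable.}
A maximal Cohen--Macaulay sheaf is locally free on $X^\sm$. Let $B\subset X^\sm$ be an
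open set on which $\Phi(E)$ is free. We view $B$ as a subset of $X'$, and let
$\widetilde B\subset R^{\theta'}$ be its preimage. By \eqref{equation:restriction}, a
basis of $\Phi(E)$ gives a frame of $E$ on $\widetilde B\cap R^{\theta'\st}$ consisting
of invariant sections.

By (c), \eqref{equation:Ce} and \eqref{equation:ab}, the set
$R^{\theta'}\setminus R^{\theta'\st}$ has codimension at least two. So the sections
extend to $\widetilde B$, and their determinant has no zeros there. It follows that the
automorphisms of any $V\in\widetilde B$ act trivially on $\End(\bigoplus_iV_i)$, and are
therefore scalars. A direct sum of stable representations with only scalar
automorphisms is stable. Hence $B\subset\M^{\theta'\st}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:rigidity}]
Choose $i$ with $d_i\neq0$ in $\kk$. The trace at the vertex $i$ splits the scalars off
$\operatorname{Lie}G=\bigoplus_jE_{j,j}$. So $\mathfrak{g}_0=\operatorname{Lie}(G/\Gm)$
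is a direct summand of $E$. The sheaves $\Phi(\mathfrak{g}_0)$ and $\Phi(R)$ are thus
maximal Cohen--Macaulay and have no higher cohomology.

By Proposition~\ref{proposition:smooth-locus} and \eqref{equation:restriction}, the
tangent sequence of the principal bundle $R^{\theta'\st}\to\M^{\theta'\st}$ gives an
exact sequence
\begin{equation}\label{equation:tangent}
  0\to\Phi(\mathfrak{g}_0)\to\Phi(R)\to\T_X\to0
\end{equation}
on $X^\sm$. This is the four-term sequence used in \cite{BBFPR}, with the scalars
removed. Push it forward to $X$. Since $Z=X\setminus X^\sm$ has codimension at least
three and the three sheaves are reflexive, each is the direct image of its
restriction. The first higher direct image of $\Phi(\mathfrak{g}_0)|_{X^\sm}$ is
$\mathcal{H}^2_Z(\Phi(\mathfrak{g}_0))=0$. So \eqref{equation:tangent} is exact on all
of $X$, and $\HH^{\geq1}(X,\T_X)=0$ follows.

For the last statement we compare with the smooth locus, as in \cite{Schlessinger}.
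Since $X$ is reduced, its first-order deformations are classified by
$\Ext^1(\Omega_X,\cO_X)$; see \cite[Theorem~2.4.1]{Sernesi}. Since $X$ is normal,
$\mathcal{H}^q_Z(\cO_X)=0$ for $q\leq1$. Hence $\Ext^1_Z(\Omega_X,\cO_X)=0$, and
restriction gives an injection
\[
  \Ext^1(\Omega_X,\cO_X)\hookrightarrow\HH^1(X^\sm,\T_X).
\]
If $\codim Z\geq4$, then $\HH^1(X^\sm,\Phi(R))$ and $\HH^2(X^\sm,\Phi(\mathfrak{g}_0))$
vanish by \eqref{equation:depth}. By \eqref{equation:tangent}, so does
$\HH^1(X^\sm,\T_X)$.
\end{proof}

\begin{example}
In the setting of Corollary~\ref{corollary:rigidity}, the vanishing of
$\HH^1(X,\T_X)$ and $\HH^2(X,\T_X)$ gives
\[
  \Ext^1(\Omega_X,\cO_X)\cong\HH^0(X,\mathcal{E}xt^1(\Omega_X,\cO_X)).
\]
For $a=b=2$ the variety of Example~\ref{example:cone} is a quadric threefold with one
node, so this space is one-dimensional. Smoothness in codimension three can therefore
not be omitted.
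\end{example}

\begin{example}
Take the $3$-Kronecker quiver with $\theta=(3,-2)$ and $\dd=(4,6)$, which is twice the
dimension vector of the running example in \cite{BBFPR}. Here $m=2$, $g=6$ and
$\dim X=21$. The boundary consists of sums of two stable representations of dimension
vector $(2,3)$. It has dimension $12$, so $c=9$, and Theorem~\ref{theorem:main} gives
vanishing in degrees $1,\dots,7$. The strictly semistable locus in $R^\theta$ only has
codimension $5$, so vanishing on the stack alone would give degrees $1,2,3$.

In this example $\theta'$ is a positive multiple of $\theta$. By
Proposition~\ref{proposition:smooth-locus}, $X$ is singular exactly along the boundary.
It is rigid in every characteristic other than $2$.
\end{example}

\end{document}
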